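\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbf R}}
\newcommand{\ld}{{\lambda}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
Let $\Delta_g\varphi_\ld+\ld\varphi_\ld=0$ on a compact manifold with a Lipschitz metric $g$. We prove that $\|\nabla\varphi_\ld\|_{L^p(B_g(x,r))}\le C\frac{\sqrt\ld}{r}\|\varphi_\ld\|_{L^p(B_g(x,r))}$ for every geodesic ball and every $0<p\le\infty$, and we obtain the sharp growth bound on shells of width $r/\sqrt\ld$. For smooth metrics and $p=\infty$ the gradient bound is a conjecture of Donnelly and Fefferman. A version for elliptic equations holds on domains with an interior Dini condition. For linear combinations of eigenfunctions on a smooth manifold we prove a local Markov inequality, with the sharp factor $\ld/r$.
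\end{abstract}

\title[Local Bernstein and Markov inequalities]{Sharp local Bernstein and Markov inequalities for eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $d\ge2$ without boundary, and let $\varphi_\ld$ be a real solution of
\begin{equation}\label{eigen}
\Delta_g\varphi_\ld+\ld\varphi_\ld=0,\qquad \ld>0.
\end{equation}
Since the work of Donnelly and Fefferman \cite{DF1}, polynomials of degree $\sqrt\ld$ have served as the model for the local behavior of $\varphi_\ld$. For the size of the derivative this model makes two different predictions. On the unit disc, differentiation increases the supremum of a holomorphic polynomial of degree $N$ by a factor of at most $N$ (Bernstein). On the interval $[-1,1]$ the best factor is $N^2$ (Markov). We show that on geodesic balls the first prediction is correct for eigenfunctions, and the second for their linear combinations.

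For smooth metrics, Donnelly and Fefferman \cite{DF2} proved a local Bernstein inequality in $L^2$ with the factor $\sqrt\ld/r$. In the supremum norm they obtained a power of $\ld$ that grows with the dimension, and they conjectured that
\begin{equation}\label{conj}
\sup_{B_g(x,r)}|\nabla\varphi_\ld|\le C(M,g)\frac{\sqrt\ld}{r}\sup_{B_g(x,r)}|\varphi_\ld|.
\end{equation}
On surfaces, Dong \cite{Do} obtained the factor $\max\{\sqrt\ld/r,\ld^{3/4}\}$. Decio and Malinnikova \cite{DM} lowered it to $\max\{\sqrt\ld/r,\sqrt\ld\log\ld\}$, and in arbitrary dimension they obtained $\max\{\sqrt\ld/r,\ld\}\log^{2+\delta}\ld$. Le Balc'h \cite{LB} then came close to \eqref{conj} at all scales. We write $S_g(x;r,R)=\{y: r<d_g(x,y)<R\}$.

\begin{thmx}[\cite{LB}]\label{lb}
Let $g$ be smooth, $1\le p\le\infty$ and $\eps>0$. There are $C$ and $r_0>0$ such that, for $r<r_0$ and $h=r/\sqrt\ld$,
\begin{align*}
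\|\nabla\varphi_\ld\|_{L^p(B_g(x,r))}&\le C\ld^{\eps}h^{-1}\|\varphi_\ld\|_{L^p(B_g(x,r))},\\
\|\varphi_\ld\|_{L^p(B_g(x,r+h))}&\le C\ld^\eps\|\varphi_\ld\|_{L^p(B_g(x,r))},\\
\|\varphi_\ld\|_{L^p(S_g(x;r,r+2h))}&\le C\ld^\eps\|\varphi_\ld\|_{L^p(S_g(x;r,r+h))}.
\end{align*}
\end{thmx}

The estimate on shells is the strongest of the three. Le Balc'h notes that $\ld^\eps$ can be replaced by a power of $\log\ld$, and that iterating his argument reduces the loss further. He also reports, as a personal communication, ongoing work of Decio, Malinnikova and Nazarov that removes the loss from the first two estimates and thus confirms \eqref{conj}. We have not seen that work, and we claim no priority for these two statements in the setting of Theorem \ref{lb}.

Our main result removes the loss from all three estimates. It requires only a Lipschitz metric, and it covers all $p>0$.

\begin{theorem}\label{main}
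Let $g$ be a Lipschitz metric on $M$ and let $0<q\le1$. There are $C=C(M,g,q)$ and $r_0=r_0(M,g)>0$ with the following property. Let $\varphi_\ld$ solve \eqref{eigen}, let $x\in M$, $0<r\le\diam M$ and $h=r/\sqrt\ld$. Then for all $q\le p\le\infty$
\begin{align}
\|\nabla\varphi_\ld\|_{L^p(B_g(x,r))}&\le C\frac{\sqrt\ld}{r}\|\varphi_\ld\|_{L^p(B_g(x,r))},\label{bern}\\
\|\varphi_\ld\|_{L^p(B_g(x,r+h))}&\le C\|\varphi_\ld\|_{L^p(B_g(x,r))},\label{growth}
\end{align}
and, if $r\le r_0$,
\begin{equation}\label{shell}
\|\varphi_\ld\|_{L^p(S_g(x;r,r+2h))}\le C\|\varphi_\ld\|_{L^p(S_g(x;r,r+h))}.
\end{equation}
\end{theorem}

\begin{remark}
\textit{(i)} The factor $\sqrt\ld/r$ is optimal for every $r$ and $p$. The theorem is a consequence of a pointwise estimate, Proposition \ref{pointeigen}.\\
\textit{(ii)} Because Lipschitz metrics are allowed, \eqref{bern} and \eqref{growth} extend to Dirichlet and Neumann eigenfunctions on smooth compact manifolds with boundary, including balls that meet the boundary.\\
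\textit{(iii)} For linear combinations of eigenfunctions with eigenvalues at most $\ld$, inequality \eqref{conj} is false. In Theorem \ref{markov} we prove that on a smooth manifold it holds with $\ld/r$ in place of $\sqrt\ld/r$, which is again optimal.
\end{remark}

The proof uses very little of the shape of a ball. A \emph{Dini modulus} is a continuous nondecreasing function $\omega:[0,1]\to[0,\infty)$ with $\int_0^1\omega(t)\,dt/t<\infty$. For a unit vector $\nu$ we define the cap
\[
D(\nu,\omega)=\{x\in\R^d: |x|<1,\ x\cdot\nu<-|x|\,\omega(|x|)\}.
\]
A domain $\Omega\subset\R^d$ satisfies the \emph{interior Dini condition} if there is a Dini modulus $\omega$ such that every $y\in\overline\Omega$ admits a $\nu$ with $y+D(\nu,\omega)\subset\Omega$. For the unit ball one can take $\omega(t)=t$. We put $\Omega_s=\{x:\dist(x,\Omega)<s\}$, and we consider real symmetric Lipschitz matrices $A(x)$ with
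\begin{equation}\label{coef}
\Lambda^{-1}|\xi|^2\le A(x)\xi\cdot\xi\le\Lambda|\xi|^2,\qquad |\nabla A|\le\gamma .
\end{equation}

\begin{theorem}\label{ellipticmain}
Let $\Omega$ be a bounded domain with the interior Dini condition, let $A$ satisfy \eqref{coef} in $\Omega_1$, and let $0<q\le1$. Suppose that $\diver(A\nabla u)=0$ in $\Omega_1$ and that $\sup_{\Omega_1}|u|\le e^N\sup_\Omega|u|$ for some $N\ge1$. Then for all $q\le p\le\infty$
\begin{equation}\label{ell}
\|u\|_{L^p(\Omega_{c/N})}+N^{-1}\|\nabla u\|_{L^p(\Omega_{c/N})}\le C\|u\|_{L^p(\Omega)},
\end{equation}
where $c,C>0$ depend only on $\Omega,\Lambda,\gamma$ and $q$.
\end{theorem}

\begin{remark}
After rescaling, this gives the factor $N/r$ on balls of any radius $r\le1$. The factor in \cite{LB} is $N^{1+\eps}/r$. In \cite{DM} it is $N\log^{2+\delta}N/r$, for smoother coefficients and for radii below a negative power of $N$. In Theorem \ref{ellipticmain}, Lipschitz continuity cannot be replaced by H\"older continuity of any order less than one, and the Dini condition cannot be dropped even for convex $C^1$ domains.
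\end{remark}

\subsection*{Plan of the paper}
In Section \ref{sell} we prove a pointwise estimate at the vertex of a cap and deduce Theorem \ref{ellipticmain}. Section \ref{seigen} applies the same estimate to eigenfunctions. Linear combinations are treated in Section \ref{ssums}. The Appendix justifies the claims of optimality.

\subsection*{Notation}
The letters $c,C$ denote positive constants that may change at each occurrence. They may depend on the dimension and on the fixed data of the statement being proved, but never on the solution, the ball, $\ld$, $N$, or the large parameter $\tau$. We write $B=B(0,1)\subset\R^d$ and $t^-=\max\{-t,0\}$. Positive eigenvalues are bounded away from zero, so constant factors can be absorbed in $e^{C\sqrt\ld}$.

\section{Elliptic PDEs}\label{sell}

We use a Carleman inequality, as do \cite{DF2} and \cite{LB}. The idea of a weight that yields an extra gain within one wavelength of a sphere is from \cite{DF2}. The idea of reaching $L^p$ by localizing along the sphere is from \cite{LB}, where it is implemented with cutoffs on small balls. Convexification of weights is classical, see \cite[Chapter 28]{Ho} and \cite{KT}. Here we build the localization into the weight. We attach a weight to a single boundary point and convexify it at every scale between the wavelength and $1$. The convexity at each scale pays for some decay along the boundary, and the total decay is integrable.

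Throughout the section
\[
Pu=\diver(A\nabla u)+Vu,
\]
where $A$ satisfies \eqref{coef} and $V$ is real and Lipschitz. Weak solutions of $Pu=0$ belong to $W^{2,2}_{loc}\cap C^1$. If $s\le1$ and $|V|\le s^{-2}$ in $B(z,s)$, then for every $q>0$
\begin{equation}\label{local}
\big(|u(z)|+s|\nabla u(z)|\big)^q\le C(\Lambda,\gamma,q)\,s^{-d}\int_{B(z,s)}|u|^q;
\end{equation}
see \cite[Chapters 8 and 9]{GT}. For $V=0$ we also use two standard consequences of the monotonicity of the frequency function \cite{GL}. They can be found, for Lipschitz coefficients, in \cite[Sections 2.2 and 2.3]{LM}.
\begin{enumerate}
\item[(F1)] Let $K$ be a compact subset of a domain $O$ and let $s>0$. There are $C$ and $\theta\in(0,1)$ such that $\sup_K|u|\le C(\sup_b|u|)^\theta(\sup_O|u|)^{1-\theta}$ for every solution in $O$ and every ball $b\subset K$ of radius $s$.
\item[(F2)] If $A(0)=Id$ and $u\not\equiv0$ is a solution in $B$, the doubling index $\mathcal N(s)=\log(\sup_{B(0,2s)}|u|/\sup_{B(0,s)}|u|)$ satisfies $\mathcal N(s)\le C(\mathcal N(s')+1)$ for $4s<s'\le c$.
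\end{enumerate}

\subsection{A Carleman inequality}

\begin{lemma}\label{carleman}
There is $\eps=\eps(d)\in(0,1/10)$ with the following property. Let $\tau>0$, let $\psi$ and $W>0$ be smooth in an open set $\Gamma\subset\R^d$, and suppose that in $\Gamma$
\begin{gather}
\begin{gathered}
|\nabla\psi+\tau e_d|\le\eps\tau,\qquad |\nabla^2\psi-We_d\otimes e_d|\le\eps W,\\
W\le\eps\tau^2,\qquad|\nabla W|\le\eps\tau W,
\end{gathered}\label{H1}\\
|A-Id|\le\eps,\quad \tau|\nabla A|\le\eps W,\quad |V|\le\eps\tau^2,\quad|\nabla V|\le\eps\tau W.\label{H2}
\end{gather}
Then every real $v\in W^{2,2}$ with compact support in $\Gamma$ satisfies
\[
\int W(|\nabla v|^2+\tau^2v^2)\le\int|e^\psi P(e^{-\psi}v)|^2 .
\]
\end{lemma}

\begin{proof}
By density we may take $v$ smooth. Put $X=A\nabla\psi$ and $Q=X\cdot\nabla\psi+V$. Then
\begin{equation}\label{split}
e^\psi P(e^{-\psi}v)=P_1v+P_2v+(2W-\diver X)v,
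\end{equation}
where $P_1v=\diver(A\nabla v)+Qv$ and $P_2v=-2X\cdot\nabla v-2Wv$. Integration by parts gives $\int P_1v\,P_2v=\int J$ with
\begin{equation}\label{J}
\begin{split}
J={}&2\sum_{i,j,k}a_{ij}(\partial_jX_k)\,\partial_iv\,\partial_kv-(\partial_XA)\nabla v\cdot\nabla v+(X\cdot\nabla Q)v^2\\
&+(2W-\diver X)(A\nabla v\cdot\nabla v-Qv^2)+2vA\nabla v\cdot\nabla W .
\end{split}
\end{equation}
Here $\partial_XA=\sum_kX_k\partial_kA$. This identity uses only that $A$ is symmetric and that $A$ and $V$ are Lipschitz.

By \eqref{H1} and \eqref{H2} we have, with dimensional implied constants,
\begin{gather*}
X=-\tau e_d+O(\eps\tau),\qquad \partial_jX_k=W\delta_{jd}\delta_{kd}+O(\eps W),\\
Q=\tau^2+O(\eps\tau^2),\qquad\nabla Q=-2\tau We_d+O(\eps\tau W).
\end{gather*}
In particular $\diver X=W+O(\eps W)$ and $X\cdot\nabla Q=2\tau^2W+O(\eps\tau^2W)$. Hence
\[
J=W\big(2(\partial_dv)^2+|\nabla v|^2+\tau^2v^2\big)+O(\eps)W(|\nabla v|^2+\tau^2v^2).
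\]
Let $\mathcal E=\int W(|\nabla v|^2+\tau^2v^2)$. For small $\eps$ we get $\|P_1v+P_2v\|_2^2\ge4\int J\ge2\mathcal E$. Since $W\le\eps\tau^2$, we also have $\|(2W-\diver X)v\|_2^2\le C\eps\mathcal E$. The lemma follows from \eqref{split} and the triangle inequality.
\end{proof}

\subsection{The weight}

\begin{lemma}\label{weight}
There are dimensional constants $\delta,c_0\in(0,1)$ and $C$ with the following property. Let $\omega$ be a Dini modulus with $\int_0^1\omega(t)\,dt/t\le\delta$, let $\tau\ge C$, and put
\[
\Sigma=\{x: |x|\le1/5,\ x_d\ge-2|x|\omega(2|x|)-5/\tau\}.
\]
Then there are an open set $\Gamma$ with $\Sigma\subset\Gamma\subset B$, and smooth functions $\psi,W$ satisfying \eqref{H1} in $\Gamma$, such that
\begin{enumerate}[(i)]
\item $W\ge c_0\tau$ in $\Gamma$, and $W\ge c_0\tau^2$ in $B(0,2/\tau)$;
\item $|\psi(x)|\le2\tau|x|$ in $\Gamma$;
\item $\psi(x)\le C-c_0\sqrt{\tau|x|}-c_0\tau|x|^2$ on $\Sigma$.
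\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=\eps/10$, $\delta=\eta^2/200$ and $\rho_0=1/(\eta^2\tau)$. We take $\tau$ so large that $\rho_0\le1/2$. For $\rho_0\le\rho\le1$ define
\begin{gather*}
\langle x\rangle_\rho=\sqrt{\rho^2+|x|^2},\qquad \ell_\rho(x)=x_d+\eta\langle x\rangle_\rho,\\
\sigma(\rho)=100\,\omega(\rho)+\frac{\eta^2}4\Big(\rho+\frac1{\sqrt{\tau\rho}}\Big).
\end{gather*}
The choice of the constants gives
\begin{equation}\label{sigma}
\int_{\rho_0}^1\sigma(\rho)\frac{d\rho}\rho\le100\delta+\frac{\eta^2}4(1+2\eta)\le\eta^2 .
\end{equation}
Let $\Gamma=\{x:|x|<1/4,\ x_d>-\frac\eta2\langle x\rangle_{\rho_0}\}$. This set is star-shaped with respect to the origin. It contains $\Sigma$, because $\omega(1/2)\le2\delta$ and $4\delta|x|+5/\tau<\frac\eta4(|x|+\rho_0)$. In $\Gamma$ we have
\begin{equation}\label{ellrho}
\frac\eta2\langle x\rangle_\rho\le\ell_\rho\le2\langle x\rangle_\rho,\qquad|\nabla\ell_\rho-e_d|\le\eta,\qquad|\nabla^2\ell_\rho|\le\frac{\eta}{\langle x\rangle_\rho}\le\frac{2\eta}{\ell_\rho},
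\end{equation}
where matrices carry the operator norm. We set
\[
\psi(x)=-\tau x_d-\tau\int_{\rho_0}^1\log\frac{\ell_\rho(x)}{\eta\rho}\,\sigma(\rho)\,d\rho,\qquad W(x)=\tau\int_{\rho_0}^1\frac{\sigma(\rho)}{\ell_\rho(x)^2}\,d\rho .
\]
Then
\[
\nabla^2\psi=\tau\int_{\rho_0}^1\big(\nabla\ell_\rho\otimes\nabla\ell_\rho-\ell_\rho\nabla^2\ell_\rho\big)\frac{\sigma(\rho)}{\ell_\rho^2}\,d\rho,
\]
so $|\nabla^2\psi-We_d\otimes e_d|\le5\eta W$ by \eqref{ellrho}. From $\ell_\rho\ge\eta\rho/2$ and \eqref{sigma} we obtain
\[
|\nabla\psi+\tau e_d|\le4\eta\tau,\qquad W\le\frac{4\tau}{\rho_0}=4\eta^2\tau^2,\qquad|\nabla W|\le\frac{8W}{\eta\rho_0}=8\eta\tau W.
\]
This proves \eqref{H1}. Since $\psi(0)=0$, it also proves (ii). The two bounds in (i) follow by keeping only $\rho\in[1/2,1]$, respectively $\rho\in[\rho_0,2\rho_0]$, in the integral defining $W$.

For $|x|\le\rho_0$, (iii) follows from (ii). Let $x\in\Sigma$ with $|x|>\rho_0$. Since $\log(1-t)\ge-2t$ for $0\le t\le1/2$,
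\[
\log\frac{\ell_\rho(x)}{\eta\rho}=\log\frac{\langle x\rangle_\rho}\rho+\log\Big(1+\frac{x_d}{\eta\langle x\rangle_\rho}\Big)\ge\log\frac{\langle x\rangle_\rho}\rho-\frac{2x_d^-}{\eta\rho}.
\]
The first term on the right is nonnegative, and it is at least $1/34$ for $2|x|\le\rho\le4|x|$. Together with \eqref{sigma} this gives
\[
\psi(x)\le2\tau x_d^--\frac{\tau|x|}{17}\left(100\,\omega(2|x|)+\frac{\eta^2}4\Big(2|x|+\frac1{2\sqrt{\tau|x|}}\Big)\right).
\]
On $\Sigma$ we have $2\tau x_d^-\le4\tau|x|\omega(2|x|)+10$, and (iii) follows.
\end{proof}

\subsection{An estimate at the vertex of a cap}
In the next statement $E$ will be the complement either of a cap or of a domain that contains the cap.

\begin{proposition}\label{point}
Given $\Lambda,\gamma$ and a Dini modulus $\omega$, there are $\kappa\in(0,1/2)$ and $C_0$ with the following property. Let $N\ge1$, let $|V|+|\nabla V|\le N^2$, and let $u$ be a bounded solution of $Pu=0$ in $B$. Suppose that $0\in E\subset B\setminus D(\nu,\omega)$ for some unit vector $\nu$, and that
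\begin{equation}\label{hyp}
\sup_B|u|\le e^N\sup_{E\cap B(0,\kappa)}|u|.
\end{equation}
Then for $\tau\ge C_0N$ and $0<q\le1$
\begin{equation}\label{pointest}
\sup_{B(0,\kappa/\tau)}\Big(|u|+\frac{|\nabla u|}\tau\Big)^q\le C\tau^d\int_{\{x\in B:\ 0<\dist(x,E)<1/\tau\}}e^{-c\sqrt{\tau|x|}}|u(x)|^q\,dx,
\end{equation}
where $c,C$ depend only on $\Lambda,\gamma,\omega$ and $q$.
\end{proposition}

\begin{proof}
We first normalize the problem. Choose a matrix $L$ such that $LL^t=A(0)$ and $L^t\nu$ is a positive multiple of $e_d$. Substitute $x=\theta Lz$ with $z\in B$, where $0<\theta\sqrt\Lambda\le1/6$. The new coefficients are $L^{-1}A(\theta Lz)L^{-t}$ and $\theta^2V(\theta Lz)$. If $\tilde\omega(t)=\Lambda\omega(\theta\sqrt\Lambda\,t)$, the cap $D(e_d,\tilde\omega)$ is mapped into $D(\nu,\omega)$. The Lipschitz constant of the new matrix and the integral $\int_0^1\tilde\omega(t)\,dt/t$ both tend to zero with $\theta$. Fixing a small $\theta=\theta(\Lambda,\gamma,\omega)$ and returning to the old letters, we may therefore assume that
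\[
A(0)=Id,\qquad|\nabla A|\le c_0\eps,\qquad\nu=e_d,\qquad\int_0^1\omega(t)\frac{dt}t\le\delta .
\]
In these coordinates we assume \eqref{hyp} with $\kappa_0=c_0/800$ in place of $\kappa$. We shall prove \eqref{pointest} with the ball $B(0,1/\tau)$ on the left and the layer $0<\dist(x,E)<6/\tau$ on the right. This implies the proposition with $\kappa=\theta\kappa_0/\sqrt\Lambda$.

Take $\psi$ and $W$ from Lemma \ref{weight}. Since $W\ge c_0\tau$, condition \eqref{H2} holds when $C_0$ is large. Let $\chi=\chi_1\chi_2$, where $\chi_1,\chi_2$ are smooth cutoffs chosen as follows. The function $\chi_1$ equals $1$ where $\dist(x,E)\le3/\tau$, vanishes where $\dist(x,E)\ge5/\tau$, and satisfies $|\nabla^k\chi_1|\le C\tau^k$ for $k\le2$. The function $\chi_2$ is fixed, equals $1$ in $B(0,1/10)$, and is supported in $B(0,1/5)$.

We claim that $\supp\chi\subset\Sigma$. This is clear for points with $|x|\le5/\tau$. For any other $x\in\supp\chi$ there is $y\in\overline E$ with $|x-y|\le5/\tau$. Then $|y|\le2|x|$ and $y_d\ge-|y|\omega(|y|)$, so $x\in\Sigma$.

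Put
\[
F=|u|+\tau^{-1}|\nabla u|,\qquad K=\supp\nabla\chi,\qquad Y=\max_Ke^{\psi/2}F.
\]
The function $P(\chi u)$ vanishes outside $K$ and is bounded by $C\tau^2F$. By Lemma \ref{weight}(iii), $\int_\Sigma e^\psi\le C\tau^{-d}$. Lemma \ref{carleman} with $v=e^\psi\chi u$ thus gives
\begin{equation}\label{key}
\tau^{d-2}\int We^{2\psi}\chi^2u^2\le C\tau^d\int_Ke^{2\psi}F^2\le CY^2 .
\end{equation}
In $B(0,2/\tau)$ we have $\chi=1$, $W\ge c_0\tau^2$ and $\psi\ge-4$. Hence \eqref{local}, with exponent $2$, yields
\begin{equation}\label{FY}
\sup_{B(0,1/\tau)}F\le CY.
\end{equation}

It remains to estimate $Y$, which we may assume to be positive. If $x\in E\cap B(0,\kappa_0)$, then in $B(x,1/\tau)$ we have $\chi=1$, $W\ge c_0\tau$ and $\psi\ge-2\kappa_0\tau-2$. So \eqref{key}, \eqref{local} and \eqref{hyp} imply
\[
\sup_B|u|\le C\tau^{1/2}e^{N+2\kappa_0\tau}Y .
\]
At the points of $K$ with $|x|\ge1/10$ we have $\psi/2\le C-4\kappa_0\tau$ and $F\le C\sup_B|u|$. At such points
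\[
e^{\psi/2}F\le C\tau^{1/2}e^{N-2\kappa_0\tau}Y\le Y/2,
\]
provided that $C_0$ is large. The maximum defining $Y$ is therefore attained at a point $z$ with $|z|<1/10$, and then $3/\tau\le\dist(z,E)\le5/\tau$. By \eqref{local} and Lemma \ref{weight}(iii),
\[
Y^q\le C\tau^d\int_{B(z,1/\tau)}e^{-\frac12qc_0\sqrt{\tau|x|}}|u(x)|^q\,dx .
\]
The ball $B(z,1/\tau)$ lies in the required layer, and \eqref{FY} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{ellipticmain}}
Let $y\in\Omega$, and choose $\nu$ with $y+D(\nu,\omega)\subset\Omega$. We apply Proposition \ref{point} to $u(y+\cdot)$ with $E=B\setminus D(\nu,\omega)$. The set $E\cap B(0,\kappa)$ contains a ball of radius $\kappa/2$. By (F1) with $K=\overline{\Omega_{1/2}}$ and $O=\Omega_1$, and by the assumption on $u$, condition \eqref{hyp} holds with $CN$ in place of $N$, uniformly in $y$. We may thus take $\tau$ to be a fixed large multiple of $N$.

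Every $w\in\Omega_{\kappa/\tau}$ lies within $\kappa/\tau$ of some such $y$. Replacing $y$ by $w$ changes the exponential in \eqref{pointest} by a bounded factor, so
\[
\big(|u(w)|+\tau^{-1}|\nabla u(w)|\big)^q\le C\tau^d\int_\Omega e^{-c\sqrt{\tau|w-z|}}|u(z)|^q\,dz .
\]
The $L^1$ norm of the kernel does not depend on $\tau$. Young's inequality in $L^{p/q}$ gives \eqref{ell}. \qed

\section{The inequality for eigenfunctions}\label{seigen}

In this section $g$ is Lipschitz, and integrals over $M$ are taken with respect to the Riemannian volume. Theorem \ref{main} is the integrated form of the following estimate.

\begin{proposition}\label{pointeigen}
There are $c_1,r_1>0$, depending only on $(M,g)$, with the following property. Let $0<q\le1$, $0<r\le\diam M$ and $0<h\le r/\sqrt\ld$. If $d_g(x,w)<r+c_1h$, then
\begin{equation}\label{pe}
\big(|\varphi_\ld(w)|+h|\nabla\varphi_\ld(w)|\big)^q\le\frac C{h^d}\int_{B_g(x,r)}e^{-c\sqrt{d_g(w,z)/h}}|\varphi_\ld(z)|^q\,dz,
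\end{equation}
with $c,C$ depending on $(M,g)$ and $q$. If in addition $r\le r_1$ and $d_g(x,w)\ge r$, the integral may be restricted to $S_g(x;r-h,r)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
A ball of radius $s$ has volume at most $Cs^d$. The kernel in \eqref{pe}, including the factor $h^{-d}$, therefore has bounded integral in each variable. Fix $h=r/\sqrt\ld$ and apply the proposition to a ball of radius $R\in[r,\diam M]$. Schur's test in $L^{p/q}$ gives
\[
\big\||\varphi_\ld|+h|\nabla\varphi_\ld|\big\|_{L^p(B_g(x,R+c_1h))}\le C\|\varphi_\ld\|_{L^p(B_g(x,R))}.
\]
The case $R=r$ contains \eqref{bern}, and at most $\lceil1/c_1\rceil$ iterations give \eqref{growth}.

Choose $r_0$ so that $r\le r_0$ implies $r+2h\le r_1$ for every positive eigenvalue. For $r+h\le R\le r+2h$, the last assertion of the proposition gives in the same way
\[
\|\varphi_\ld\|_{L^p(S_g(x;r,R+c_1h))}\le C\|\varphi_\ld\|_{L^p(S_g(x;r,R))}.
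\]
Iterating from $R=r+h$ we obtain \eqref{shell}.
\end{proof}

Two lemmas are needed for Proposition \ref{pointeigen}. Composing the charts of a finite atlas with affine maps, we obtain for each $y\in M$ a chart centered at $y$ in which $g(0)=Id$. Its size and the Lipschitz constant of $g$ are controlled uniformly in $y$. We call it the chart at $y$, and we shrink it so that lengths are distorted by at most a factor of $2$. Since $g(z)=Id+O(|z|)$, there is $s_*\in(0,1)$ such that in this chart
\begin{equation}\label{distance}
\big|d_g(z,z')-|z-z'|\big|\le Cs^2\qquad\text{if }|z|,|z'|\le2s,\ s\le s_*.
\end{equation}

The first lemma is the doubling estimate of \cite{DF1}; for sums compare \cite{JL}. We repeat the usual argument (see \cite[Section 2.4]{LM}) to make clear that a Lipschitz metric suffices. For a sum $f=\sum_{\ld_k\le\ld}\varphi_k$ of eigenfunctions with distinct eigenvalues $\ld_k$, let
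\begin{equation}\label{lift}
U(x,t)=\sum_{\ld_k\le\ld}\varphi_k(x)\cosh(\sqrt{\ld_k}\,t).
\end{equation}
This function is harmonic on $M\times\R$. We denote by $m(x,s)$ the supremum of $|U|$ over the ball of radius $s$ centered at $(x,0)$.

\begin{lemma}\label{doubling}
If $\ld$ is at least the first positive eigenvalue, then $m(x,2s)\le e^{C\sqrt\ld}m(x,s)$ for $0<s\le1/2$. Moreover, $\sup_{B_g(x,2s)}|\varphi_\ld|\le e^{C\sqrt\ld}\sup_{B_g(x,s)}|\varphi_\ld|$ for all $s>0$.
\end{lemma}

\begin{proof}
Normalize $U$ so that $\sup_{M\times[-1,1]}|U|=1$. By \eqref{local} and orthogonality,
\[
1\le C\|U\|_{L^2(M\times[-2,2])}\le Ce^{2\sqrt\ld}\sup_M|f|.
\]
Applying (F1) along a chain of charts, we get $m(x,s_0)\ge e^{-C(s_0)\sqrt\ld}$ for all $x$ and each fixed $s_0>0$. This bounds the doubling index by $C\sqrt\ld$ at radii that are bounded below. Fact (F2), applied in the chart at $x$, extends the bound to smaller radii. For a single eigenfunction we have
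\[
\sup_{B_g(x,s)}|\varphi_\ld|\le m(x,s)\le e^{s\sqrt\ld}\sup_{B_g(x,s)}|\varphi_\ld|.
\]
This gives the last claim for $s\le1/2$. For larger $s$ it follows from the lower bound for $m(x,1/2)$.
\end{proof}

We cannot use normal coordinates for a Lipschitz metric. The second lemma finds caps inside geodesic balls by means of \eqref{distance} alone.

\begin{lemma}\label{caps}
Let $\omega(t)=t^{1/3}$. There is $a=a(M,g)\in(0,1/4)$ with the following property. If $0<r\le\diam M$ and $d_g(x,y)\le r$, then the chart at $y$ contains $B(0,ar)$, and $arD(\nu,\omega)\subset B_g(x,r)$ for some unit vector $\nu$.
\end{lemma}

\begin{proof}
If $d_g(x,y)\le r/2$, any $\nu$ will do once $a$ is small. Otherwise let $z(s)$ be a shortest path from $y$ to $x$, parametrized by arc length. We consider $0<s\le s_1=a_1r$. The constant $a_1\le1/2$ is chosen so small that $s_1\le s_*$ and $s/2\le|z(s)|\le2s$.

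Put $\nu(s)=-z(s)/|z(s)|$. For $s/2\le s'\le s$, both $|z(s)-z(s')|$ and $|z(s)|-|z(s')|$ equal $s-s'+O(s^2)$ by \eqref{distance}. Hence
\[
|z(s)||z(s')|\,|\nu(s)-\nu(s')|^2=|z(s)-z(s')|^2-\big(|z(s)|-|z(s')|\big)^2=O(s^3).
\]
Summing over dyadic scales, we see that $\nu=\lim_{s\to0}\nu(s)$ exists and that $|\nu(s)-\nu|\le C\sqrt s$.

Let $0<|\xi|\le s\le s_1$. We have
\[
|\xi-z(s)|\le|z(s)|+\xi\cdot\nu(s)+\frac{|\xi|^2}{2|z(s)|}.
\]
Together with \eqref{distance} this gives
\[
d_g(x,\xi)\le r-s+d_g(z(s),\xi)\le r+\xi\cdot\nu+C\Big(|\xi|\sqrt s+\frac{|\xi|^2}s+s^2\Big).
\]
Choosing $s=s_1^{1/3}|\xi|^{2/3}$, we find a constant $C_2\ge2$ such that
\[
d_g(x,\xi)\le r+\xi\cdot\nu+C_2|\xi|\big(|\xi|/s_1\big)^{1/3}\qquad\text{for }|\xi|\le s_1 .
\]
With $a=a_1/C_2^3$, the right-hand side is less than $r$ for $\xi\in arD(\nu,\omega)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointeigen}]
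Let $d_g(x,y)\le r$, and let $a,\nu,\omega$ be as in Lemma \ref{caps}. In the chart at $y$ set $u(z)=\varphi_\ld(arz)$ for $z\in B$. Then $Pu=0$ with
\[
A(z)=\big(\sqrt{\det g}\,g^{-1}\big)(arz),\qquad V(z)=(ar)^2\ld\sqrt{\det g(arz)}.
\]
Condition \eqref{coef} holds with uniform constants, and $|V|+|\nabla V|\le C\ld$. Let $\kappa$ be the corresponding constant of Proposition \ref{point}. Suppose that $E\cap B(0,\kappa)$ contains a ball of radius $\kappa/4$. Then a bounded number of applications of Lemma \ref{doubling} gives \eqref{hyp} with $N=C\sqrt\ld$. We may therefore use Proposition \ref{point} with $\tau=C_1r/h\ge C_1\sqrt\ld$, where $C_1=C_1(M,g)\ge1$ is large. The ball on the left of \eqref{pointest} then covers $B_g(y,c_1h)$ with $c_1=a\kappa/(2C_1)$.

Now let $d_g(x,w)<r+c_1h$. If $w\in B_g(x,r)$, take $y=w$. Otherwise let $y$ be the point at distance $r$ from $x$ on a shortest path to $w$. In both cases $d_g(y,w)<c_1h$. The set $E=B\setminus D(\nu,\omega)$ is admissible, and its layer in \eqref{pointest} lies in $D(\nu,\omega)$. Rescaling, and replacing $d_g(y,z)$ by $d_g(w,z)$ at the cost of a constant, we obtain \eqref{pe}.

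For the last assertion we have $d_g(x,y)=r$, and we take instead
\[
E=\{z\in B: d_g(x,arz)\ge r\}.
\]
This set contains $0$ and misses $D(\nu,\omega)$. If $r_1$ is small, $x$ lies in the chart at $y$, and we put $e=-x/|x|$. For $z\in B(\kappa e/2,\kappa/4)$ we have $|arz-x|\ge|x|+a\kappa r/4$. So \eqref{distance} gives
\[
d_g(x,arz)\ge r+a\kappa r/4-Cr^2\ge r
\]
after a further decrease of $r_1$. Thus $E$ is admissible. Finally, $0<\dist(z,E)<1/\tau$ implies $r-h<d_g(x,arz)<r$, which is the required restriction.
\end{proof}

\begin{remark}
Let $M$ be a smooth compact manifold with boundary. As in \cite{DF3}, its double $\widetilde M$ carries a Lipschitz metric, and a Dirichlet or Neumann eigenfunction extends to an eigenfunction on $\widetilde M$ by odd or even reflection. The folding map $\pi:\widetilde M\to M$ does not increase distances, so
\[
B_M(x,r)\subset B_{\widetilde M}(x,r)\subset\pi^{-1}(B_M(x,r)).
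\]
The $L^p$ norms over the two balls thus differ by at most a factor $2^{1/p}$, and \eqref{bern} and \eqref{growth} hold on $M$.
\end{remark}

\section{A Markov inequality for sums of eigenfunctions}\label{ssums}

We now assume that $g$ is smooth. A bound for a sum $f$ on a ball controls its extension \eqref{lift} only on a disc of codimension one in $M\times\R$. We open up the edge of this disc with a square root, as one does for polynomials on an interval. The equation degenerates along the edge, but the degeneracy contributes a term of favorable sign to \eqref{J}.

\begin{theorem}\label{markov}
Let $g$ be smooth, and let $f$ be a real linear combination of eigenfunctions with eigenvalues at most $\ld$. Then for all $x\in M$ and $0<r\le\diam M$
\[
\sup_{B_g(x,r)}|\nabla f|\le C(M,g)\frac\ld r\sup_{B_g(x,r)}|f|.
\]
\end{theorem}

\begin{proof}
We may assume that $f$ is not constant. Fix $r_2\le1$ smaller than half the injectivity radius. Every point of $B_g(x,r)$ lies on the boundary of a ball of radius $\min\{r/3,r_2\}$ contained in $B_g(x,r)$. It is therefore enough to prove that
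\begin{equation}\label{goal}
|\nabla f(w)|\le C\ld\mu/r\quad\text{if }d_g(x,w)=r\le r_2,\qquad\text{where }\mu=\sup_{B_g(x,r)}|f|.
\end{equation}
In this proof $\eps$ is a new small dimensional constant. The constants in $O(\cdot)$ depend only on $d$.

\emph{Coordinates.} Take geodesic polar coordinates about $x$, and magnify a neighborhood of $(w,0)\in M\times\R$ by the factor $1/(ar)$, where $a=a(M,g,\eps)$ is small. We obtain coordinates $(s,t,y)\in\R\times\R\times\R^{d-1}$ centered at $(w,0)$, with $d_g(x,\cdot)=r+ars$. For $|s|,|t|,|y|<1$ the rescaled metric is $ds^2+dt^2+H(s,y)$. After a linear normalization of $y$, the matrix $G=H^{-1}$ satisfies $|G-Id|+|\nabla G|\le\eps$. Let $\mu_1$ be the supremum of $|U|$ over this box.

Put $s+it=\zeta^2/2$ with $\zeta=\zeta_1+i\zeta_2$, and let $u(\zeta,y)=U(s,t,y)$ on
\[
\Gamma=\{(\zeta,y):\zeta_1\ge0,\ |\zeta|^2+|y|^2<\eps^2\}.
\]
Let $A$ be the block diagonal matrix with blocks $Id_2$ and $|\zeta|^2G$. Write $P=\diver(A\nabla\cdot)$ and $Zv=(\nabla_\zeta v,|\zeta|\nabla_yv)$. Since $U$ is harmonic and $|Zu|=|\zeta||\nabla U|$, we have $|Pu|\le C|Zu|$. The face $\zeta_1=0$ is mapped into $\{t=0,\ s\le0\}$, and $U$ is even in $t$. Hence
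\begin{equation}\label{face}
|u|\le\mu\quad\text{and}\quad\partial_1u=0\qquad\text{on }\{\zeta_1=0\},
\end{equation}
where $\partial_j=\partial/\partial\zeta_j$ for $j=1,2$.

\emph{The weight.} For $\tau\ge\eps^{-3}$ define
\begin{gather*}
\varrho=\big((\eps^3\tau)^{-4}+|\zeta|^4+|y|^2\big)^{1/4},\qquad\ell=\zeta_1+\eps\varrho,\qquad W_1=\tau^{1/2}\ell^{-3/2},\\
\psi=-\tau\zeta_1+\frac\tau2\zeta_1^2-\eps\tau(\zeta_2^2+|y|^2)-4\sqrt{\tau\ell},\qquad W=\tau+W_1 .
\end{gather*}
The last term of $\psi$ has gradient $-2\ell W_1\nabla\ell$ and Hessian $W_1(\nabla\ell\otimes\nabla\ell-2\ell\nabla^2\ell)$. We have $\eps\varrho\le\ell\le2\varrho$ and $\tau\ell\ge\eps^{-2}$, so $\ell W_1\le\eps\tau$ and $|\zeta|W\le2\tau$. Moreover $|\partial_2\varrho|\le|\zeta|/\varrho\le1$, and by homogeneity $\partial_\zeta^\alpha\partial_y^\beta\varrho=O(\varrho^{1-|\alpha|-2|\beta|})$ for $|\alpha|+|\beta|\le2$. It follows that in $\Gamma$
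\begin{equation}\label{H3}
\begin{gathered}
\partial_1\psi=-\tau+O(\eps\tau),\qquad\partial_2\psi=O(\eps|\zeta|W),\qquad\nabla_y\psi=O(\eps W),\\
\nabla_\zeta^2\psi=We_1\otimes e_1+O(\eps W),\qquad|\zeta||\nabla_\zeta\nabla_y\psi|+|\zeta|^2|\nabla_y^2\psi|=O(\eps W),\\
W=O(\eps\tau^2),\qquad ZW=O(\eps\tau W).
\end{gathered}
\end{equation}

\emph{The Carleman inequality.} Let $\chi$ be a smooth radial cutoff that equals $1$ in $B(0,\eps/2)$ and is supported in $B(0,\eps)$. We apply \eqref{split} and \eqref{J} to $v=e^\psi\chi u$, with $V=0$. The vector field $X$ has components $X'=\nabla_\zeta\psi$ and $X''=|\zeta|^2G\nabla_y\psi$. By \eqref{H3},
\begin{gather*}
X'=-\tau e_1+O(\eps\tau),\qquad X''=O(\eps\tau|\zeta|),\\
\nabla_\zeta X''=O(\eps|\zeta|W),\qquad\nabla_yX''=O(\eps W).
\end{gather*}
So the first term of \eqref{J} equals $2W(\partial_1v)^2+O(\eps W)|Zv|^2$. We also have $\diver X=W+O(\eps W)$, $Q=\tau^2+O(\eps\tau^2)$, and
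\[
X\cdot\nabla Q=2(\nabla^2\psi)X\cdot X+O(\tau|\zeta||\nabla_y\psi|^2)=2\tau^2W+O(\eps\tau^2W).
\]
The second term of \eqref{J} equals
\[
-2(\zeta_1\partial_1\psi+\zeta_2\partial_2\psi)\,G\nabla_yv\cdot\nabla_yv-|\zeta|^2(\partial_XG)\nabla_yv\cdot\nabla_yv .
\]
Here $-\zeta_1\partial_1\psi\ge0$. The other contributions are $O(\eps W)|Zv|^2$, by \eqref{H3} and because $W\ge\tau$. The last term of \eqref{J} is $O(\eps\tau W)|v||Zv|$. We can thus fix $\eps$ so small that
\[
J\ge\tfrac12W(|Zv|^2+\tau^2v^2),\qquad(2W-\diver X)^2\le\tfrac1{100}\tau^2W .
\]

The integration by parts now produces a boundary term: $\int_\Gamma P_1v\,P_2v=\int_\Gamma J+\int_{\zeta_1=0}J_0$, where
\[
J_0=2\,\partial_1v\,(X\cdot\nabla v+Wv)-\partial_1\psi\,(A\nabla v\cdot\nabla v-Qv^2).
\]
By \eqref{face}, $\partial_1v=v\,\partial_1\psi$ on the face. Hence
\[
J_0\ge\frac\tau4|Zv|^2-C\tau^2|v||Zv|-C\tau^3v^2\ge-C\tau^3v^2 .
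\]
As in Lemma \ref{carleman}, we conclude that
\begin{equation}\label{carl2}
\int_\Gamma W(|Zv|^2+\tau^2v^2)\le C\int_\Gamma e^{2\psi}|P(\chi u)|^2+C\tau^3\int_{\zeta_1=0}v^2 .
\end{equation}

\emph{Conclusion.} In $\Gamma$ we have
\[
\psi\le-\eps\tau(|\zeta|^2+|y|^2)-4\sqrt{\eps\tau\varrho}.
\]
By \eqref{face} and the substitution $(\zeta_2,y)\mapsto(\tau\zeta_2,\tau^2y)$, the last term of \eqref{carl2} is at most $C\tau^{4-2d}\mu^2$. On $\supp\nabla\chi$ we have $\psi\le-\eps^3\tau/4$ and $|u|+|Zu|\le C\mu_1$. Therefore
\[
e^\psi|P(\chi u)|\le C(|Zv|+\tau|v|)+Ce^{-\eps^3\tau/4}\mu_1\qquad\text{in }\Gamma.
\]
Since $W\ge\tau$, the first summand is absorbed in \eqref{carl2} for large $\tau$. We are left with
\begin{equation}\label{carl3}
\tau^2\int_\Gamma We^{2\psi}\chi^2u^2\le C\tau^{4-2d}\mu^2+Ce^{-\eps^3\tau/2}\mu_1^2 .
\end{equation}
On $\Gamma\cap B(0,\eps^3/32)$ we have $\psi\ge-\eps^3\tau/8$ for large $\tau$. The image of this set in the variables $(s,t,y)$ contains a fixed ball about the origin, and $ds\,dt=|\zeta|^2d\zeta_1d\zeta_2$. By \eqref{local} and Lemma \ref{doubling}, the left-hand side of \eqref{carl3} is therefore at least $e^{-\eps^3\tau/4-C\sqrt\ld}\mu_1^2$. We take $\tau=C_1\sqrt\ld$ with $C_1$ large, and the last term of \eqref{carl3} is absorbed.

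Finally, on $\Pi=\{\zeta_1\ge0,\ |\zeta|<1/\tau,\ |y|<1/\tau^2\}$ we have $W\ge c\tau^2$ and $\psi\ge-C$. So $\int_\Pi u^2\le C\tau^{-2d}\mu^2$, and hence
\[
\int_{B(0,\tau^{-2}/2)}U^2\,ds\,dt\,dy\le C\tau^{-2(d+1)}\mu^2 .
\]
Estimate \eqref{local} in dimension $d+1$ gives $|\nabla U(0)|\le C\tau^2\mu$. Undoing the magnification, we obtain \eqref{goal}.
\end{proof}

\section*{Appendix}

We show here that the exponents and the hypotheses are optimal in the sense stated in the introduction. The examples are classical or are built from known ones.

\subsection*{The exponents}
On the unit sphere $S^2$, with polar angle $\theta$ and longitude $\vartheta$, the function $\varphi=\sin^n\theta\cos n\vartheta$ has eigenvalue $n(n+1)$. For $\theta<r$ it satisfies $|\nabla\varphi|\ge\frac nr\sin^n\theta\,|\sin n\vartheta|$. So $\|\nabla\varphi\|_p\ge\frac nr\|\varphi\|_p$ on the ball of radius $r$ about the pole, for all $p$ and all $r\le\pi$. Thus \eqref{bern} is sharp.

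On the flat torus $\R^d/2\pi\mathbf Z^d$ let $f(x)=T_n(\sin x_1/\sin r)$, where $T_n$ is the Chebyshev polynomial and $r\le1$. This is a sum of eigenfunctions with eigenvalues at most $n^2$. We have $|f|\le1$ in $B(0,r)$ and $|\nabla f(re_1)|=n^2\cot r$. Thus Theorem \ref{markov} is sharp.

\subsection*{The coefficients}
Mandache \cite{Ma} constructed a symmetric uniformly elliptic matrix $A$ in $\R^3$, H\"older continuous of every order less than one, and a smooth nonzero solution of $\diver(A\nabla u)=0$ that vanishes in a half-space. Place the origin inside this half-space. Let $m(r)=\sup_{B(0,r)}|u|$, and let $R>0$ be the largest zero of $m$. For $R<r<R+1$ put
\[
N(r)=1+\log\frac{m(2R+2)}{m(r)}.
\]
Suppose that Theorem \ref{ellipticmain} were true for H\"older coefficients, with $\Omega=B$ and $p=\infty$. After rescaling it would give $m'(r)\le\sup_{B(0,r)}|\nabla u|\le CN(r)m(r)$ almost everywhere, that is, $N'\ge-CN$. Then $N(r)$ would stay bounded as $r$ decreases to $R$, which contradicts $m(R)=0$.

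\subsection*{The domain}
Let $\Omega\subset\mathbf C$ be a bounded convex domain in the lower half-plane with $0\in\partial\Omega$. Suppose that the conclusion of Theorem \ref{ellipticmain} holds on $\Omega$ for harmonic functions and $p=\infty$. We claim that
\begin{equation}\label{dini}
\int_{-1}^1\frac{\dist(t,\Omega)}{t^2}\,dt<\infty .
\end{equation}
If the boundary near $0$ is the graph of $-|t|\omega(|t|)$, this is the Dini condition for $\omega$. It fails for the $C^1$ boundary given by $\omega(t)=1/\log(1/t)$.

Let $\mathcal G$ be the Green function of $\mathbf C\setminus\overline\Omega$ with pole at infinity. By Bernstein's lemma \cite[Theorem 5.5.7]{Ra}, $\mathcal G(z)$ is the supremum of $\frac1n\log|F(z)|$ over all $n\ge1$ and all polynomials $F$ of degree $n$ with $\sup_\Omega|F|=1$. Multiply such an $F$ by a unimodular constant so that $\sup_\Omega|\operatorname{Re}F|=1$. Then \eqref{ell} applies to $\operatorname{Re}F$ with $N=Cn$, and it gives $\sup_\Omega|F'|\le Cn$. Iteration and Taylor's formula at $0$ yield $|F(is)|\le e^{Cns}$. Hence $\mathcal G(is)\le Cs$ for $s>0$.

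On the other hand, Harnack's inequality in exterior tangent discs of radius $2$ shows that $\mathcal G(t)\ge c\dist(t,\Omega)$ for $|t|\le1$. Since $\mathcal G$ is positive and harmonic in the upper half-plane,
\[
C\ge\frac{\mathcal G(is)}s\ge\frac c\pi\int_{-1}^1\frac{\dist(t,\Omega)}{s^2+t^2}\,dt .
\]
Letting $s\to0$ we obtain \eqref{dini}.

\end{document}
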